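\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\mc}{\mathcal}
\nc{\mf}{\mathfrak}
\nc{\hG}{\widehat G}
\nc{\hg}{\widehat{\mathfrak g}}
\nc{\bG}{\mathbf G}
\nc{\bM}{\mathbf M}
\nc{\bN}{\mathbf N}
\nc{\bs}{{\bar\sigma}}
\nc{\cusp}{\mathrm{cusp}}
\nc{\IC}{\mathrm{IC}}
\nc{\Gr}{\mathrm{Gr}}
\nc{\Par}{\mathrm{Par}}
\nc{\Art}{\mathrm{Art}}
\nc{\Reg}{\mathrm{Reg}}
\nc{\Kos}{\mathrm{Kos}}
\nc{\Fr}{\mathrm{Fr}}
\nc{\Hom}{\on{Hom}}
\nc{\Ext}{\on{Ext}}
\nc{\Ind}{\on{Ind}}
\nc{\Rep}{\on{Rep}}
\nc{\tr}{\on{tr}}
\nc{\pH}{{}^p\!H}
\nc{\sm}{\smallsetminus}

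\title[Decomposition above arbitrary parameters]{Decomposition of the pure cohomology of shtukas above arbitrary Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

V.~Lafforgue and X.~Zhu \cite{LZ} proved the Arthur--Kottwitz heuristic \cite[(8.3)]{ICM} for the cuspidal cohomology of stacks of shtukas above elliptic Langlands parameters. We prove it above \emph{every} parameter for the pure quotient of this cohomology. The group is split semisimple. The level, the characteristic, the legs and the cohomological degree are arbitrary. We also show that every parameter which occurs comes from an elliptic Arthur parameter, whose $SL_2$ gives the degree and the Lefschetz operators.

Sections~\ref{intro} and~\ref{cases} contain the statements. Section~\ref{earlier} compares them with earlier work and outlines the proof, which occupies the remaining sections.

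\section{Introduction}\label{intro}

Let $X$ be a smooth projective geometrically connected curve over $\mathbb F_q$, let $N\subset X$ be a finite subscheme, and let $G$ be a split semisimple group. The coefficient field is $\Lambda=\overline{\mathbb Q}_\ell$, with a chosen square root of $q$. We write $\mathbb T_N$ for the Hecke algebra of level $N$ and $\hg$ for the Lie algebra of $\hG$. Let $\Gamma$ be the Weil group of $X\sm N$. The map $\deg:\Gamma\to\mathbb Z$ sends geometric Frobenius to $1$, and its kernel is denoted by $\Gamma_0$.

A parameter is a continuous homomorphism $\sigma:\Gamma\to\hG(\Lambda)$, and $S_\sigma$ is its centralizer. A semisimple parameter is elliptic if $S_\sigma$ is finite. For a finite set $I$ and a representation $W$ of $\hG^I$, we let $W_{\sigma^I}$ be the resulting representation of $\Gamma^I$.

Let $\mc H^j_{I,W}$ be the $j$-th cohomology sheaf with compact support of the stack of shtukas over $(X\sm N)^I$. The coefficient is the Satake sheaf of $W$, normalized to be fibrewise perverse and pure of weight $0$. We use the following known facts.

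\begin{thm}[\cite{VL,X1,X2}]\label{known}
The sheaves $\mc H^j_{I,W}$ are ind-lisse. Their fibres $H^j_{I,W}$ are $\mathbb T_N\times\Gamma^I$-modules, functorial in $W$ and compatible with fusion. The Hecke-finite part $H^{\cusp}_{I,W}\subset\bigoplus_jH^j_{I,W}$ has finite dimension. It is the sum of the generalized eigenspaces $(H^{\cusp}_{I,W})_\sigma$ of the excursion operators, indexed by semisimple parameters.
\end{thm}

By \cite{De}, $H^j_{I,W}$ has weights $\le j$. Let $P^j_{I,W}$ be its quotient of weight $j$, and put $P_{I,W}=\bigoplus_jP^j_{I,W}$. The image $(P^{\cusp}_{I,W})_\sigma$ of $(H^{\cusp}_{I,W})_\sigma$ in $P_{I,W}$ is the \emph{pure quotient} of $(H^{\cusp}_{I,W})_\sigma$.

An Arthur parameter is a homomorphism $\psi:\Gamma\times SL_2\to\hG$ which is algebraic on $SL_2$ and restricts on $\Gamma$ to a semisimple parameter, pure of weight $0$. It is elliptic if its centralizer $S_\psi$ is finite. We put
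\[
\sigma_\psi(\gamma)=\psi\big(\gamma,\on{diag}(q^{\deg\gamma/2},q^{-\deg\gamma/2})\big),
\qquad e_\psi=d\psi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right).
\]
The main result is the following.

\begin{thm}\label{main}
Let $\sigma$ be any semisimple parameter.
\begin{enumerate}
\item There is a graded vector space $\mf A_\sigma$, with commuting actions of $\mathbb T_N$ and of the algebraic group $S_\sigma$, such that for all $I$ and $W$
\begin{equation}\label{formula}
(P^{\cusp}_{I,W})_\sigma=(\mf A_\sigma\otimes W_{\sigma^I})^{S_\sigma}.
\end{equation}
\item If $\mf A_\sigma\ne0$, then $\sigma=\sigma_\psi$ for an elliptic Arthur parameter $\psi$, unique up to conjugation.
\item In that case $S_\sigma/S_\psi$ is the open orbit in the vector space
\[
\mf e_\sigma=\{e\in\hg:\ \on{Ad}(\sigma(\gamma))e=q^{\deg\gamma}e\ \text{for all }\gamma\},
\]
and $\mf A_\sigma$ is a torsion-free $\mc O(\mf e_\sigma)$-module. If $\mf A_\psi$ is its fibre at $e_\psi$, restriction to the open orbit gives injections
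\begin{equation}\label{arthur}
(P^{\cusp}_{I,W})_\sigma\hookrightarrow(\mf A_\psi\otimes W_{\sigma_\psi^I})^{S_\psi}.
\end{equation}
They take degree $j$ to weight $j$ for the diagonal torus of $SL_2$, and the Lefschetz operator of each leg to $e_\psi$ acting on that leg.
\end{enumerate}
The maps \eqref{formula} and \eqref{arthur} commute with $\mathbb T_N\times\Gamma^I$, with morphisms in $W$ and with fusion.
\end{thm}

We deduce this from a statement about all of $P_{I,W}$, cuspidal or not. Let $\bs:\Gamma_0\to\hG$ be a semisimple homomorphism which extends to a parameter. Let $S$ be its centralizer and $\mf s=\on{Lie}S$. The extensions of $\bs$ to $\Gamma$ form an $S$-torsor $\Par_\bs$, on which $S$ also acts by conjugation. Consider the scheme
\[
\Art_\bs=\{(\tau,e)\in\Par_\bs\times\mf s:\ \on{Ad}(\tau(\gamma))e=q^{\deg\gamma}e\ \text{for all }\gamma\}.
\]
Drinfeld's construction and the Lefschetz operator give $S$-equivariant graded $\mc O(\Art_\bs)$-modules $\mf P_\bs$ such that $P_{I,W}=\bigoplus_\bs(\mf P_\bs\otimes W)^S$; see Section~\ref{coh}.

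\begin{thm}\label{tf}
The module $\mf P_\bs$ is torsion-free: each of its associated primes is the generic point of an irreducible component of $\Art_\bs$.
\end{thm}

\begin{rem}
By \eqref{formula}, the excursion operators act on $(P^{\cusp}_{I,W})_\sigma$ by scalars, and $\Gamma^I$ acts semisimply. So the nilpotents that \cite[Remarque 1.5]{LZ} could not exclude do not occur on the pure quotient. Non-elliptic $\sigma$ do occur there. For example, the top-degree cohomology of Drinfeld's surfaces lies above parameters of one-dimensional automorphic representations.
\end{rem}

\begin{rem}
We make no assertion about the part of $H^j_{I,W}$ of weight $<j$, and we do not treat non-split groups. The $S_\sigma$-multiplicities of $\mf A_\sigma$ are finite by Theorem~\ref{known}, so $\mf A_\sigma$ has finite dimension when $\sigma$ is elliptic. We do not prove that $\mf A_\psi$ has finite dimension when $e_\psi\ne0$.
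\end{rem}

\section{The tempered case and the case of $PGL_r$}\label{cases}

Call $\sigma$ tempered if it is pure of weight $0$. Then $(H^{\cusp}_{I,W})_\sigma$ has weight $0$, by the Eichler--Shimura relations, so its pure quotient is its whole part of degree $0$. Moreover $\sigma_\psi$ is tempered only if $e_\psi=0$. Theorem~\ref{main} therefore gives the following.

\begin{cor}
If $\sigma$ is tempered and not elliptic, then $(H^{\cusp}_{I,W})_\sigma$ vanishes in the middle degree $0$, for all $I$ and $W$. Hence in the middle degree the formula of \cite[Proposition 1.2]{LZ} holds, with $\mf A_\sigma$ of finite dimension, above every tempered parameter.
\end{cor}

For $G=PGL_r$, an Arthur parameter is elliptic exactly when it is irreducible. Its centralizer is then the centre $\mu_r$, which acts trivially on $\mf A_\psi$.

\begin{cor}
For $G=PGL_r$, the space $(P^{\cusp}_{I,W})_\sigma$ vanishes unless $\sigma=\sigma_\psi$ with $\psi=\rho\boxtimes\on{Sym}^{d-1}$, where $\rho$ is irreducible of rank $r/d$. In that case it embeds in $\mf A_\psi\otimes(W^{\mu_r})_{\sigma^I}$.
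\end{cor}

\section{Relation with the conjectures of Arthur and Kottwitz}\label{earlier}

The right side of \eqref{arthur} has the shape conjectured by Kottwitz \cite{Ko} for the intersection cohomology of Shimura varieties. For elliptic $\sigma$, formula \eqref{formula} is the degree $0$ part of the theorem of \cite{LZ}. That theorem rests on the rigidity of $\sigma$, which fails for all other parameters.

The later results that we know of on non-elliptic parameters concern $W=\mathbf 1$, where $P_{I,W}$ is the space of compactly supported automorphic functions. For $N=\emptyset$, Gaitsgory, V.~Lafforgue and Raskin \cite{GLR} attach elliptic Arthur parameters to cusp forms by means of the geometric Langlands equivalence. Their Theorems 0.4.3 and 0.4.4 are the closest antecedent of Theorem~\ref{tf}. At arbitrary level, the preprints \cite{OA} construct Arthur parameters for cusp forms without proving ellipticity. They also use derived Satake, Frobenius traces and Wakimoto sheaves. We use none of these results, nor the geometric Langlands equivalence.

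Here is the plan of the proof. We must show that every associated prime of $\mf P_\bs$ has dimension at least $\dim S$, which is an estimate of depth. Setting $e=0$ in the derived sense amounts to imposing a Whittaker condition at auxiliary points (Section~\ref{whit}). With two such points, Hecke eigensheaves deform along with their eigenvalue. This forces their translates by $\Rep(S)$ to leave every quasi-compact open set (Theorem~\ref{escape}). It follows that the fibre at $e=0$ is controlled by flat $\mc O(\Par_\bs)$-modules (Proposition~\ref{depth}). A regular sequence in the coordinates of $e$ completes the argument.

Several ideas come from elsewhere. Commutator relations such as Lemma~\ref{comm} appear in \cite{LW,Liu,WW}. That derived Satake classes give a connection along the stack of local systems is an idea of Beraldo \cite{Be}. The exactness of Hecke functors on tempered sheaves is due in characteristic $0$ to F{\ae}rgeman and Raskin \cite{FR}. The functor $\Pi$ of Section~\ref{lisse} is a finite substitute for Beilinson's projector \cite{AG}. The use of weights to reach geometrically semisimple parameters is close to \cite{GLiR}. The finite map in Lemma~\ref{local} is modelled on \cite{AH}.

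\section{Non-deformability of parameters}

Fix a faithful representation $V$ of $\hG$ and put $r=\dim V$. Since $\det V$ is trivial, every irreducible representation of $\hG$ occurs in a tensor power of $V$.

\begin{lem}\label{orbits}
Let $\pi$ be a group and $\mf a$ a semisimple finite-dimensional quotient of $\Lambda[\pi]$. The scheme of homomorphisms $\pi\to\hG$ which act on $V$ through $\mf a$ is a finite disjoint union of reduced $\hG$-orbits.
\end{lem}

\begin{proof}
This scheme is closed in $\Hom_{\rm alg}(\mf a,\on{End}V)$, hence of finite type. A tangent vector is a cocycle in $\hg$ which becomes a coboundary in $\on{End}V$. It is a coboundary in the direct summand $\hg$. So every orbit is an open subscheme.
\end{proof}

\begin{lem}\label{components}
The scheme $\Art_\bs$ has pure dimension $\dim S$. Let $\sigma\in\Par_\bs$ be semisimple, and let $Z$ be an irreducible component on which the semisimplification of $\tau$ is always conjugate to $\sigma$. Then $\sigma=\sigma_\psi$ for an elliptic $\psi$, unique up to conjugation, and $S_\sigma e_\psi$ is open in $\mf e_\sigma$. The orbit of $(\sigma,e_\psi)$ is a reduced open subscheme of $\Art_\bs$, isomorphic to $S/S_\psi$ and dense in $S\cdot Z$.
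\end{lem}

\begin{proof}
The element $e$ is nilpotent, so it lies in one of finitely many $S$-orbits. The fibre over $e$ is empty or a torsor under the stabilizer $S_e$. This gives the dimension, and shows that $Z$ is the closure of the $S^\circ$-orbit of a connected component of such a fibre.

Complete $e$ to an $\mf{sl}_2$-triple $(e,h,f)$ in $\mf s$, with centralizer $C\subset S$. The unipotent radical of $S_e$ is transitive on these triples. So we may choose $\tau$ in our connected component such that $\psi(\gamma)=\tau(\gamma)q^{-h\deg\gamma/2}$ centralizes the triple. After multiplying by $C^\circ$ we may assume that it also preserves a pinning of $C^\circ$. Then $S_\psi=C^{\psi(\Gamma)}$ is reductive. It contains no non-trivial torus, because twisting $\tau$ by a torus stays in $Z$ and changes the character of $V_\tau$. Hence $S_\psi$ is finite.

By \cite[1.3.9--1.3.12]{De}, the Zariski closure of $\bs(\Gamma_0)$ has semisimple neutral component, and a power of Frobenius acts through $\psi$ as an element of this closure times an element centralizing $\psi(\Gamma)$. The latter lies in $S_\psi$, so it has finite order. Thus the Zariski closure of $\psi(\Gamma)$ has semisimple neutral component, and $\psi|_\Gamma$ is pure of weight $0$ by \cite[VII.6]{LL}. In particular $\tau=\sigma_\psi$ is semisimple, and we may assume $\tau=\sigma$.

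By purity, $h$ is determined by $\sigma$, so the stabilizer of $(\sigma,e)$ is $S_\psi$. Purity also shows that the eigenspaces $\mf s_1=\on{Lie}S_\sigma$ and $\mf s_q=\mf e_\sigma$ of Frobenius on $\mf s$ are the parts of $\hg^{\psi(\Gamma)}$ of $h$-weights $0$ and $2$. Therefore $\on{ad}e:\mf s_1\to\mf s_q$ is surjective, with kernel $\on{Lie}S_\psi=0$. Frobenius is semisimple on $\mf s$, so this bijectivity says that the tangent space of $\Art_\bs$ at $(\sigma,e)$ equals that of the orbit. It also says that $S_\sigma e$ is open in $\mf e_\sigma$, which gives the uniqueness of $\psi$.
\end{proof}

\section{Cohomology of stacks of shtukas}\label{coh}

The cohomology at level $N$ is a direct summand of the cohomology at any higher level, so we assume $N\ne\emptyset$. We work over $k=\overline{\mathbb F}_q$, with the stable $\infty$-categories of ind-constructible sheaves of \cite{AG}. Constructibility is understood on quasi-compact open sets. Weights refer to a finite field over which all our auxiliary choices are defined. For weights and the decomposition theorem on stacks, see \cite{BBD,Sun}.

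\subsection*{Kernels}
Put $\mc B=\on{Bun}_{G,N}$ and $U=X\sm N$. For a stack $\mc Z$ of parameters, the Hecke functor $T_W$ takes sheaves on $\mc B\times\mc Z$ to sheaves on $\mc B\times\mc Z\times U^I$. Its fibre at $y\in U^I$ is denoted by $T_{W,y}$. It preserves purity, and its values are universally locally acyclic (ULA) over $U^I$. It has \emph{bounded propagation}: the restriction of $T_W\mc F$ to a quasi-compact open set depends only on the restriction of $\mc F$ to a larger one.

A kernel is a sheaf on $\mc B\times\mc B$. Kernels are composed using $*$-pullback and $!$-pushforward. The unit $\Delta$ is the $!$-pushforward of $\Lambda$ by the diagonal. Put
\[
\tr(\mc K)=R\Gamma_c\big(\mc B,(\Fr,\mathrm{id})^*\mc K\big).
\]
By base change, $\mc H^j_{I,W}$ is the $j$-th cohomology sheaf of $\tr(T_W\Delta)$. Since $\Fr$ commutes with Hecke functors, $\tr(T_W\mc K)$ and $\tr(\mc KT_W)$ are identified up to Frobenius on the legs. This \emph{cyclicity}, together with $T_W\Delta=\Delta T_W$, gives the partial Frobenius morphisms; see \cite{AG,GKRV}.

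\subsection*{The Lefschetz operator}
Let $\IC_W$ be the Satake sheaf of $W$. By \cite{BF}, in the equivariant derived category of the affine Grassmannian $\Gr$ one has, compatibly with convolution,
\begin{equation}\label{BF}
\Ext^*(\IC_{\mathbf 1},\IC_W)=\big(\on{Sym}(\hg^*[-2](-1))\otimes W\big)^{\hG}.
\end{equation}
So $\Ext^j$ is pure of weight $j$, and every class of positive degree factors through the generator $c:\IC_{\mathbf 1}\to\IC_{\hg}[2](1)$.

Let $L_W$ be the cup product on $\IC_W$ with the first Chern class of an ample determinant line bundle. It is natural in $W$ and is a derivation for convolution. By \eqref{BF} we may thus rescale $c$ on the simple factors of $\hg$ so that $L_W$ is $c*\IC_W$ followed by the action $\hg\otimes W\to W$. As $U$ is affine and $\Ext^1=0$, the class $c$ and this identity extend uniquely over $U$. We obtain a natural map
\[
c:\mc F\boxtimes\Lambda_U\to T_{\hg}\mc F[2](1).
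\]

Over $U^2$, the maps $c*\IC_W$ and $\IC_W*c$, with $c$ at the first leg and $W$ at the second, are canonically identified away from the diagonal. Their difference is a class of degree $2$ with support on the diagonal. By the ULA property, such a class is the class of the diagonal times an element $\delta_W\in\Hom_{\hG}(W,\hg\otimes W)$.

\begin{lem}\label{comm}
One has $\delta_W(w)=\sum_iY_i\otimes Y^iw$, where $(Y_i)$ and $(Y^i)$ are dual bases of $\hg$ for a non-degenerate invariant form independent of $W$.
\end{lem}

\begin{proof}
Let $W'$ and $W$ be irreducible, of highest weights $\lambda$ and $\mu$. Composing $\delta_W$ with the action of $\hg$ on $W'$ gives the difference between $L_{W'}*\IC_W$ and $\IC_W*L_{W'}$. These come from two line bundles which are identified away from the diagonal. Restrict to the section $t_{y_1}^\lambda t_{y_2}^\mu$, which lies in the open stratum. There the identification has order $(\lambda,\mu)$ along the diagonal, where $(\ ,\ )$ is, up to sign, the definite form of the determinant bundle. So the difference acts by $(\lambda,\mu)$ on the product of the highest weight vectors.

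As $\lambda$ varies, this determines the component of $\delta_W(w_\mu)$ in $\hg\otimes w_\mu$, and it agrees with the stated formula. That component determines a $\hG$-map $W\to\hg\otimes W$.
\end{proof}

\subsection*{The modules $\mf P_\bs$}
Let $\Reg=\mc O(\hG)$. Drinfeld's construction \cite[\S6]{LZ} makes $H_{\{0\},\Reg}$ a $\hG$-equivariant module over the functions $\tau\mapsto f(\tau(\gamma))$ on $\Hom(\Gamma,\hG)$, with $H_{I,W}=(H_{\{0\},\Reg}\otimes W)^{\hG}$. The map $c$ adds an action, of degree $2$, of the coordinates of an element $e\in\hg$. These coordinates commute with each other, with the functions of $\tau$ and with $\mathbb T_N$, and $\on{Ad}(\tau(\gamma))e=q^{\deg\gamma}e$. Indeed, all these are identities between maps of ind-lisse sheaves, which are clear when the legs are in general position.

The whole structure passes to $P_{\{0\},\Reg}$. Pure lisse sheaves are geometrically semisimple \cite[3.4.1]{De}. By Lemma~\ref{orbits}, $P_{\{0\},\Reg}$ is thus a direct sum of modules lying over the reduced orbits $\hG/S$ of the various $\bs$. The fibre at $\bs$ is $\mf P_\bs$.

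\subsection*{Two uniform bounds}

\begin{lem}\label{bounds}
There is a constant $C$, depending only on $X$, $N$ and $G$, such that:
\begin{enumerate}
\item $\Delta\in{}^pD^{\le C}$ and $\tr({}^pD^{\le0})\subset D^{\le C}$;
\item $H^j_{I,W}=0$ for all $j<-C$ and all $I$, $W$.
\end{enumerate}
\end{lem}

\begin{proof}
The letter $C$ denotes various such constants. Every $G$-bundle has a Borel reduction in which the simple roots have degree $\ge-C$ \cite{Ha}. In such a reduction the $H^1$ of the positive root bundles have bounded dimension. So these $B$-bundles are covered by countably many families of bounded dimension, and $\mc B$ is stratified by gerbes $Z\to|Z|$ with $\dim|Z|\le C$. Let $a$ be the dimension of the automorphism groups on $Z$.

(1) We have $\dim Z=\dim|Z|-a$, and the image of $Z$ under the diagonal or under $(\Fr,\mathrm{id})$ has dimension $\dim|Z|-2a$. The stalks of $\Delta$ over $Z$ lie in degrees $\le2a$, which gives the first bound. For constructible $\mc K\in{}^pD^{\le0}$, after refining the strata, the stalks of $(\Fr,\mathrm{id})^*\mc K$ on $Z$ lie in degrees $\le2a-\dim|Z|$. Applying $R\Gamma_c$ adds at most $2\dim Z$, which gives the second bound.

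(2) For $\mc E\in\mc B(k)$, let $\epsilon_{\mc E}$ be the $!$-pushforward of $\Lambda$ from the point $\mc E$. The stalks of $T_{W,y}\Delta$ are the complexes
\[
R\Gamma_c(\mc B,T_{W,y}\epsilon_{\mc E}\otimes\epsilon_{\mc E'}).
\]
The map from a Schubert variety to $\mc B$ is affine, since isomorphisms with bounded poles form an affine scheme. By Artin's theorem $T_{W,y}\epsilon_{\mc E}\in{}^pD^{\ge0}$, so these stalks lie in degrees $\ge-\dim\mc B$. We will improve this to $a(\mc E)+a(\mc E')-C$. That suffices: as $N\ne\emptyset$, connected automorphism groups are unipotent, so $R\Gamma_c(Z,-)$ lowers degrees by at most $2a$.

Fix $z\in U(k)$ and a large constant $D$. Take a reduction of $\mc E$ as above. Let $Q=MQ_u$ be the standard parabolic whose Levi factor has the simple roots of degree $<D$. Choose a central cocharacter $\mu$ of $M$ such that modifying by $\mu$ at $z$ lowers the degrees of the other simple roots into $[D,D+C]$. For $D$ large, each root bundle $\mc L$ of $Q_u$ has $H^1(X,\mc L(-N))=0$, before and after the modification. In particular $\mc E$ comes from an $M$-bundle. Let $\mc E_0$ be its modification and put $l=|\langle2\rho_G,\mu\rangle|$. Then $a(\mc E)\le h^0(\on{ad}\mc E)\le l+C$.

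Give $\mc E$ and $\mc E_0$ the Iwahori structures at $z$ defined by the reduction. The modifications of $\mc E$ in the same relative position as $\mc E_0$ form a cell $\mathbb A^l$, which is an orbit of $Q_u(\mc O_z)$. By the vanishing of $H^1$, this family of bundles with level structure is constant. So at Iwahori level the standard sheaf of the cell takes $\epsilon_{\mc E}$ to $\epsilon_{\mc E_0}[-l]$. If $\nabla$ is its inverse, then
\[
\epsilon_{\mc E}=\nabla*\epsilon_{\mc E_0}[-l].
\]
Up to conjugation by one of finitely many invertible objects, $\nabla$ is a Wakimoto sheaf $J_\lambda$.

By \cite[\S3]{AB} there is a triangulated functor on $D^b\on{Coh}^{\hG}(\hG/\widehat B)$ which sends $W'\otimes\mc O(\nu)$ to $Z_{W'}*J_\nu$. Here $Z_{W'}$ is central and projects to $\IC_{W'}$ on $\Gr$. Resolve the diagonal of $\hG/\widehat B$ equivariantly by external products of line bundles tensored with representations. The diagonal is a retract of a sufficiently long finite truncation of this resolution. Hence every $\mc O(\lambda)$ is a retract of an iterated extension of objects $W'\otimes\mc O(\nu)[i]$, with $i\le C$ and $\nu$ in a fixed finite set.

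Therefore, on $\mc B$, the sheaf $\epsilon_{\mc E}[l]$ is a retract of an iterated extension of objects $T_{W',z}\,p_!K[i]$ with $i\le C$. Here $p:\Gr\to\mc B$ is the family of modifications of $\mc E_0$ at $z$, and $K$ lies in a fixed finite set of constructible complexes. Do the same for $\mc E'$, and apply the bound $-\dim\mc B$ at the points of the supports of the two complexes $K$. This gives the improved bound.
\end{proof}

\section{Whittaker sheaves}\label{whit}

Choose distinct points $v_1,v_2\in U(k)$, and remove their Frobenius orbits from $U$. Twist $G$ by the $G^{\rm ad}$-bundle $\check\rho(\mc O(v_1+v_2))$, and let $\mc B'$ classify torsors under the twisted group with level structure along $N+v_1+v_2$. The functors $T_W$ act on $\mc B'$ over $U$, and $G\times G$ acts at $v_1,v_2$.

Let $B_u$ and $B_u^-$ be opposite maximal unipotent subgroups. A sheaf on $\mc B'\times\mc Z$ is \emph{Whittaker} if at both points it is $B_u^-$-equivariant against a fixed non-degenerate Artin--Schreier sheaf $\chi$. Let $e_\chi$ be the corresponding idempotent for convolution on $G$. Let $\mc A$ be the abelian category of constructible perverse Whittaker sheaves whose simple constituents descend to pure sheaves over finite fields. We omit Tate twists when they play no role.

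\begin{lem}\label{local}
Let $j:U\to U\cup\{v_1,v_2\}$ be the inclusion. On Whittaker sheaves, $c$ extends to a map
\[
\tilde c:\mc F\boxtimes\Lambda\to j_!T_{\hg}\mc F[2].
\]
It comes from a map of local Hecke kernels, so it commutes with Hecke functors at other points.
\end{lem}

\begin{proof}
Let $v$ be $v_1$ or $v_2$. Near $v$, bundles with level structure are torsors under the dilatation $\mc G$ of $G$ along the identity at $v$. On the Hecke stack of $\mc G$, the map $c$ extends to $\bar c:\IC_{\mathbf 1}\to Rj_*\IC_{\hg}[2]$. It is enough to show that its fibre $\bar c_v$ becomes zero after convolution with $e_\chi$. Since $\mc G(\mc O_v)$ is pro-unipotent, this may be checked on the affine Grassmannian of $\mc G$, without equivariance.

Let $t$ be a coordinate at $v$ and let $y$ be the coordinate of the leg. Let $\Gr^\circ$ be the intersection of the support of $\IC_{\hg}$ with the big cell. We regard the big cell as the group of polynomial maps $g:\mathbb A^1\to G$ with $g(0)=1$. The map
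\[
(g,y)\mapsto g\big(t/(t-y)\big)
\]
sends $\Gr^\circ\times\mathbb A^1$ to the affine Grassmannian of $\mc G$. For $y\ne0$ it is an open immersion into the support of $\IC_{\hg}$. For $y=0$ it is $\mathrm{ev}:\Gr^\circ\to G$, $g\mapsto g(1)$. Taking $!$-pushforwards, we see that $\bar c_v$ factors through the conjugation-equivariant map
\[
\mathrm{ev}_!(c):\delta_1\to\mathrm{ev}_!\IC_{\hg}[2]
\]
of complexes on $G$.

Let $Y\subset\Gr^\circ$ be the closed subset of maps with values in $B_u$. We claim that $\mathrm{ev}:Y\to B_u$ is finite. Write $g(s)=\prod_\alpha u_\alpha(p_\alpha(s))$ and put $\mathrm{ev}_s(g)=(p_\alpha(s)/s)_\alpha$, for $s\in\mathbb A^1$. These maps are homogeneous for the contracting action of $2\check\rho$, so $\mathrm{ev}_s$ is finite exactly when $\mathrm{ev}_s^{-1}(0)=\{1\}$. The set of $s$ where this fails is closed and stable under scaling. If it contains $1$, it contains $0$. In that case Borel's fixed point theorem gives, in $\mathrm{ev}_0^{-1}(0)$, a one-dimensional orbit of the maximal torus extended by loop rotation. This orbit consists of elements $u_\alpha(bs^n)$ with $n\ge2$. Its closure in $\Gr$ contains a torus-fixed point $\pm n\check\alpha$. That is impossible, since $\pm n\check\alpha$ is not a weight of $\hg$.

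By \cite[Theorem 3.5]{MV}, the cohomology of $\IC_{\hg}|_{\Gr^\circ}$ with support in $Y$ lies in degree $0$. So the $B$-equivariant map $\Lambda_Y\to\IC_{\mathbf 1}\to\IC_{\hg}[2]$ is a sum of maps which factor through Chern classes of characters of $B$. By finiteness there is a map $\Lambda_{B_u}\to\mathrm{ev}_!\Lambda_Y$, and the same holds for $\Lambda_{B_u}\to\delta_1\to\mathrm{ev}_!\IC_{\hg}[2]$. Induce from $B$ to $G$. Then $\Lambda_{B_u}$ becomes the Springer sheaf $\mathrm{Spr}$, and the non-zero map $\mathrm{Spr}\to\delta_1$ splits because $\mathrm{Spr}$ is semisimple. Hence $\mathrm{ev}_!(c)$ is a sum of maps which factor through the maps $\mathrm{Spr}\to\mathrm{Spr}[2]$ defined by line bundles on $G/B$.

Finally, the constant sheaf on the unipotent radical of a Borel subgroup kills $e_\chi$ unless that subgroup is opposite to $B^-$. So $\mathrm{Spr}*e_\chi$ is computed on the open cell of $G/B$, where all line bundles are trivial.
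\end{proof}

\begin{lem}\label{exact}
For $y\in U^I(k)$, the functor $T_{W,y}$ preserves $\mc A$.
\end{lem}

\begin{proof}
It suffices to treat one leg and a simple $\mc F\in\mc A$. Suppose that $c:\mc F\boxtimes\Lambda_U\to T_{\hg}\mc F[2]$ is non-zero on perverse cohomology. By semisimplicity it then has a retraction there. So $\tilde c$ gives a map $\mc F\boxtimes\Lambda\to\mc F\boxtimes j_!\Lambda$ which is the identity over $U$, and this is impossible. Thus $c$ is zero on perverse cohomology, and by the ULA property so is its fibre $c_y$.

The complex $T_{W,y}\mc F$ is a sum of shifts of simple objects of $\mc A$. Hence $L_W$, which factors through $c_y$, is zero on its perverse cohomology. By the relative hard Lefschetz theorem, $T_{W,y}\mc F$ is perverse.
\end{proof}

Let $\mc W$ be the Iwahori--Whittaker sheaf on the orbit of $\check\rho$ in $\Gr_{G^{\rm ad}}$, pure of weight $0$. By \cite[\S3]{BGMRR} it is clean, and
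\begin{equation}\label{CS}
\Ext^*(\mc W,\mc W*\IC_W)=W^{\hG},\quad\text{placed in degree }0.
\end{equation}
Convolution with $\mc W$ at $v_1$ and $v_2$ is a functor $\Phi$ from sheaves on $\mc B$ to Whittaker sheaves on $\mc B'$. By cleanness it has a left adjoint $\Phi^L$ which is also given by a local kernel. Both have bounded amplitude, do not increase weights, and commute with Hecke functors over $U$. The composite $\Phi^L\Phi$ is convolution at $v_1$ and $v_2$ with an object $\Kos$ of the derived Satake category, which satisfies $\Hom(\Kos,-)=\Hom(\mc W,\mc W*-)$.

\begin{lem}\label{koszul}
There are exact triangles
\[
\Kos\to\IC_{\mathbf 1}\to K',\qquad K''\to K'\to\IC_{\hg}[2](1)
\]
such that $\IC_{\mathbf 1}\to K'\to\IC_{\hg}[2](1)$ is $c$, $K'$ has weights $\le0$, and $K''$ has weights $\le-1$.
\end{lem}

\begin{proof}
Let $K'$ be the cone of the counit. By \eqref{CS}, $\Ext^*(K',\IC_W)$ is the part of \eqref{BF} of positive degree. So $c$ factors through $K'$, which defines $K''$, and $\Ext^j(K',\IC_W)$ is pure of weight $j$. The map to it from $\Ext^j(\IC_{\hg}[2](1),\IC_W)$ is surjective, so $\Ext^j(K'',\IC_W)$ is pure of weight $j+1$. The resulting lower bounds on weights extend to all targets of weights $\ge0$. Taking as target the direct image of $\Lambda$ from a point gives the required bounds on stalks.
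\end{proof}

\section{Hecke-lisse sheaves}\label{lisse}

Fix $y_0\in U(k)$, put $\pi=\pi_1(U,y_0)$, and write $W\otimes\mc F$ for $T_{W,y_0}\mc F$. We normalize perversity relative to the legs. By the K\"unneth formula, perverse sheaves on $\mc Y\times U^I$ whose constituents are external products with local systems on the factors $U$ are the same as perverse sheaves on $\mc Y$ with a continuous action of $\pi^I$.

We call $\mc F\in\mc A$ \emph{Hecke-lisse} if $T_V\mc F$ has this form. Then all $T_W\mc F$ do. Such objects form a Serre subcategory stable under $W\otimes-$. By fusion, the action of $\pi$ on $W\otimes\mc F$ is compatible with tensor products. So $\mc F$ is naturally a module over $\mc O(\Hom(\pi,\hG))$, viewed as an algebra in $\Rep(\hG)$. We say that $\mc F$ has \emph{type $\mf a$} if $\Lambda[\pi]$ acts on $V\otimes\mc F$ through its quotient $\mf a$.

Suppose that a perverse kernel $\mc K$ has type $\mf a$ in its first variable. Then each $\pH^i(\mc K\circ\mc F)$ has type $\mf a$, with the action induced from $\mc K$. Indeed, the action is encoded by a map $(V\otimes\mc K)\boxtimes\mf a\to T_V\mc K$ which is split surjective on the fibres over $U$, and such a map survives composition with $\mc F$.

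From now on fix $\bs$. Let $\mf a_m$ be the quotient of $\Lambda[\pi]$ whose modules are the local systems having a filtration of length $m$ with graded pieces sums of constituents of $V_\bs$. It has finite dimension, since the groups $\Ext^1$ between these constituents do. The algebra $\mf a_1$ is semisimple. By Lemma~\ref{orbits}, an object of type $\mf a_1$ splits according to finitely many orbits. We say that $\mc F$ has \emph{type $\bs$} if it is a module over the functions on the orbit $\hG/S$ of $\bs$. On such objects $\Rep(S)$ acts by
\[
\rho\otimes\mc F=\Ind_S^{\hG}(\rho)\otimes_{\mc O(\hG/S)}\mc F .
\]

Let $\mf a=\mf a_m$, and let $\mc L$ be the local system with fibre $\mf a$ on which $\gamma$ acts by right multiplication by $\gamma^{-1}$. Since $\bs$ extends to $\Gamma$, it has a Frobenius structure fixing $1$. It is mixed of weights $\le0$: the quotient $\mf a_1$ has weight $0$ by \cite{LL}, and the radical is generated by duals of groups $H^1$, which have negative weights by \cite{De}. Put
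\[
\Pi\mc F=R\Gamma_c\big(U^r,T_{V^{\boxtimes r}}\mc F\otimes\mc L^{\boxtimes r}\big)[2r](r).
\]
This functor does not increase weights. It is right $t$-exact on complexes with cohomology in $\mc A$, by Lemma~\ref{exact}. The inclusion $\det:\mathbf 1\to V^{\otimes r}$, the vector $1^{\otimes r}$ and the Gysin map of the point $(y_0,\dots,y_0)$ define $u:\mc F\to\Pi\mc F$.

\begin{lem}\label{proj}
If $\mc F\in\mc A$ has type $\mf a$, then $\mc F\to\pH^0(\Pi^n\mc F)$ is injective for all $n$. For any complex $\mc K$ with cohomology in $\mc A$, the image of $\pH^i(\mc K)\to\pH^i(\Pi\mc K)$ has type $\mf a$.
\end{lem}

\begin{proof}
By truncation we may assume $\mc K=\mc F\in\mc A$ and $i=0$. Let $\mc Q$ be the largest quotient of $T_{V^{\boxtimes r}}\mc F$ which is of the external form above, with each factor $\pi$ acting through $\mf a$. By adjunction, $\pH^0(\Pi\mc F)$ is the fibre of $\mc Q$ at $(y_0,\dots,y_0)$, and $u$ is $\det$ followed by the projection. If $\mc F$ has type $\mf a$, this fibre is $V^{\otimes r}\otimes\mc F$. This gives the first assertion.

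In general, let $\overline{\mc F}$ be the image of $u$. Over the diagonal $U\subset U^r$, the map $\det$ induces $\mc F\boxtimes\Lambda_U\to\mc Q|_U$, with image $\overline{\mc F}\boxtimes\Lambda_U$. Applying $T_V$ at the same moving point gives a map $T_V\mc F\to T_V(\mc Q|_U)$ with image $T_V\overline{\mc F}$.

Let $\mc N\subset T_V\mc F$ be the kernel of the largest external quotient on which $\pi$ acts through $\mf a$. By adjunction $T_{V^{\boxtimes(r-1)}}\mc N$ maps to zero in $\mc Q$. Also $\mc Q$ is symmetric in the $r$ legs. Since $\bigwedge^{r+1}V=0$, the map $x\mapsto x\otimes\det$ from $V$ to $V\otimes V^{\otimes r}$ is a signed sum of $r$ permuted maps, each of which puts $x$ among the last $r$ factors. Each term therefore sends $\mc N$ to zero in $T_V(\mc Q|_U)$. So $T_V\overline{\mc F}$ is a quotient of $T_V\mc F/\mc N$.
\end{proof}

\section{A finiteness theorem for Hecke eigensheaves}

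\begin{thm}\label{escape}
Let $\mc F\in\mc A$ be simple of type $\bs$, and let $\Omega\subset\mc B'\times\mc Z$ be open and quasi-compact. Then $(\rho\otimes\mc F)|_\Omega=0$ for all but finitely many irreducible representations $\rho$ of $S$.
\end{thm}

Choose $\gamma_1\in\pi$ in an inertia group at $v_1$, with non-zero image in $\mathbb Z_\ell(1)$. Note that $\bs(\gamma_1)=1$. For $Y\in\hg$, define a function on $\Hom(\pi,\hG)$ by
\[
\xi_Y(\tau)=\on{Tr}_V\big(Y(\tau(\gamma_1)-1)\big).
\]
For Hecke-lisse $\mc N$, let $\xi^n\mc N$ be the image of the resulting map $\on{Sym}^n(\hg)\otimes\mc N\to\mc N$. Let $R=\bigoplus_nR_n$ be the quotient of $\on{Sym}(\hg)$ by the ideal generated by the $S$-invariants of positive degree.

\begin{lem}\label{jets}
There are objects $\mc F_n\in\mc A$, $n\ge0$, all of type $\mf a_{2^r}$, and surjections $\mc F_n\to\mc F$, such that $\xi^n\mc N\simeq R_n\otimes\mc F$ for every subobject $\mc N\subset\mc F_n$ which surjects onto $\mc F$.
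\end{lem}

\begin{proof}
By a \emph{deformation} we mean a triple $(A,\sigma_A,\mc F_A)$ of the following kind.
\begin{itemize}
\item $A$ is a finite-dimensional local $\Lambda$-algebra with an action of $S$.
\item $\sigma_A:\pi\to\hG(A)$ is a continuous $S$-equivariant lift of $\bs$.
\item $\mc F_A\in\mc A$ is a Hecke-lisse module over $\Ind_S^{\hG}A$, with monodromy $\sigma_A$.
\item The functor $M\mapsto M\otimes_A\mc F_A$ on finite $S$-equivariant $A$-modules, defined by inducing to $\hG$, is exact and sends $\Lambda$ to $\mc F$.
\end{itemize}
Deformations can be pushed forward to quotients of $A$. We now show how to enlarge $A$.

Put $U'=(U\sm\{y_0\})\cup\{v_1,v_2\}$. This curve is affine, so $j_!\hg_{\sigma_A}$ has cohomology on it only in degree $1$. The group $H_A=H^1(U',j_!\hg_{\sigma_A})$ is therefore free over $A$. It is equivariantly isomorphic to $A\otimes H$, where $H=H_\Lambda$. The map $\tilde c$ gives
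\[
\mc F_A\to R\Gamma(U',j_!T_{\hg}\mc F_A)[2]=H_A\otimes_A\mc F_A[1],
\]
that is, an extension
\[
0\to H_A\otimes_A\mc F_A\to\mc F'\to\mc F_A\to0 .
\]
The object $\mc F'$ is Hecke-lisse. As $y_0\notin U'$, the construction commutes with $W\otimes-$, so $\mc F'$ is a module over $\Ind A$. Let $A'=A\oplus H_A$ with $H_A^2=0$. Projecting to $\mc F_A$ and then including the subobject makes $\mc F'$ a module over $\Ind A'$. The exactness condition holds by the local criterion for flatness.

We compute the monodromy of $\mc F'$. By Lemma~\ref{comm}, $T_W\mc F'$ is the Baer sum of two extensions. The first is obtained by applying the construction to $T_W\mc F_A$, and has monodromy $\sigma_A$. The second is defined by $\delta_W$ times the class of the diagonal in $U'\times U$. It is canonically split at $y_0$, and is obtained by $-\otimes_A\mc F_A$ from the extension of local systems on $U$ defined by the same class. By the formula for $\delta_W$, it is given by a cocycle $\kappa:\pi\to H_A\otimes\hg$ which does not depend on $W$. Thus $(A',(1+\kappa)\sigma_A,\mc F')$ is a deformation.

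The class of the diagonal induces Poincar\'e duality. So for $A=\Lambda$, the cocycle $\kappa$ is, up to sign, the natural map
\[
H^*=H^1_c(U',Rj_*\hg_\bs)\to Z^1(\pi,\hg_\bs).
\]
Its value at $\gamma_1$ is a non-zero multiple of the residue $H^*\to\hg$ at $v_1$. This residue is surjective, because the obstruction group is dual to the space of global sections vanishing at $v_2$. Hence $\xi_Y$ takes the value $\iota(Y)$ on $\Lambda\oplus H$, where $\iota:\hg\to H$ is an injective $S$-map.

Start from $(\Lambda,\bs,\mc F)$ and iterate $n$ times. We obtain a deformation over $(\Lambda\oplus H)^{\otimes n}$ in which $\xi_Y\equiv\sum_i\iota(Y)^{(i)}$ modulo the square of the maximal ideal. Choose an $S$-equivariant retraction $p$ of $\iota$, and consider
\[
(\Lambda\oplus H)^{\otimes n}\to R[\varepsilon_1,\dots,\varepsilon_n]/(\varepsilon_1^2,\dots,\varepsilon_n^2),\qquad x^{(i)}\mapsto p(x)\varepsilon_i .
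\]
Let $A_n$ be the image, and $\mc F_n$ the induced deformation over $A_n$.

We have $A_n^S=\Lambda$, so $\sigma_{A_n}$ and $\bs$ have the same traces on $V$. By the Cayley--Hamilton theorem, every element of $\mf r=\ker(\Lambda[\pi]\to\mf a_1)$ has $r$-th power zero on $V\otimes A_n$. By the Nagata--Higman theorem $\mf r^{2^r}$ acts by zero. So $\mc F_n$ has type $\mf a_{2^r}$.

Finally, $\xi_{Y_1}\cdots\xi_{Y_n}=n!\,Y_1\cdots Y_n\,\varepsilon_1\cdots\varepsilon_n$ in $A_n$. So $\on{Sym}^n(\hg)\otimes\mc F_n\to\mc F_n$ factors through $\on{Sym}^n(\hg)\otimes\mc F$, and by exactness its image is $R_n\otimes\mc F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{escape}]
Call a sequence $(\mc N_n)$ of Hecke-lisse objects \emph{small} if, for every quasi-compact open set, there is an $m$ such that all the $\xi^m\mc N_n$ vanish on it. Subquotients of small sequences are small. So are extensions: first choose $m$ for the subobjects, then choose $m'$ for the quotients on the larger open set given by the bounded propagation of $\on{Sym}^m(\hg)\otimes-$, and take $m+m'$.

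Choose a quasi-compact $G\times G$-stable open substack $i:\Omega'\to\mc B'$ with $i^*\mc F\ne0$. Let $\mc K\in\mc A$ be a mixed kernel on $\mc B'\times\Omega'$, of type $\mf a=\mf a_{2^r}$ and of weights $\le w$. On its pure subquotients the monodromy is semisimple, so $\gamma_1$ acts trivially. Hence $\xi^m\mc K$ has weights $\le w-m$, and it vanishes on any given quasi-compact open set for large $m$. It follows that, for each $b$, the sequence $\pH^b(\mc K\circ\mc F_n)$ is small.

Let $\mc K_0$ be the kernel of the Whittaker projector, restricted to $\mc B'\times\Omega'$. Thus $\mc K_0\circ\mc F_n=i_!i^*\mc F_n$. Use the functor $\Pi$ attached to $\mf a$, and consider the spectral sequences
\[
\pH^b\big(\pH^{b'}(\Pi^m\mc K_0)\circ\mc F_n\big)\ \Longrightarrow\ \pH^{b+b'}(\Pi^mi_!i^*\mc F_n).
\]
They are concentrated in a range $b,b'\le C$ which is independent of $m$ and $n$. By Lemma~\ref{proj} and the previous paragraph, the map induced by $u$ on each term has small image. So, modulo small sequences, $u$ lowers a filtration of length at most $2C+1$ on $\pH^0$. For $m=2C+1$, the images of
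\[
u^m:\pH^0(i_!i^*\mc F_n)\to\pH^0(\Pi^mi_!i^*\mc F_n)
\]
therefore form a small sequence.

Let $\mc N_n$ be the image of $\pH^0(i_!i^*\mc F_n)$ in $\mc F_n$. Since $u^m$ is injective on $\mc F_n$, it is a quotient of the above image. So $(\mc N_n)$ is small. Moreover $\mc N_n$ surjects onto $\mc F$, as $\mc F$ is simple and $i^*\mc F\ne0$. By Lemma~\ref{jets}, $R_n\otimes\mc F$ vanishes on $\Omega$ for large $n$.

Every irreducible representation of $\hG/Z(\hG)$ occurs in $\on{Sym}(\hg)$, by Kostant's theorem. Hence so does every irreducible representation of $S/Z(\hG)$, and by Nakayama's lemma it occurs in $R$. This proves the theorem for $\rho$ trivial on $Z(\hG)$. Any $\rho$ is contained in $W\otimes\rho_0$, with $\rho_0$ of that kind and $W$ in a fixed finite set of representations of $\hG$. The general case follows by bounded propagation.
\end{proof}

\section{Drinfeld's construction for kernels}

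Let $\Sigma\subset U(k)$ be the Frobenius orbit of $y_0$, and put $\bG=\hG^\Sigma$. Through the Hecke functors at $\Sigma$ on both sides, $\Rep(\bG^2)$ acts on kernels. A \emph{central} kernel is a module over the algebra $\mc O(\bG)\in\Rep(\bG^2)$, that is, a kernel which commutes with the action of $\Rep(\bG)$. The kernel $\Delta$ is central. Central kernels are preserved by $T_W$, by $\Pi$, and by local Hecke operators outside $\Sigma$.

The graph of $\Fr$ is central up to the cyclic permutation of $\Sigma$. So for every kernel $\mc K$, the complex
\[
\underline{\tr}(\mc K)=\tr\big(\mc O(\bG^2)\otimes\mc K\big)
\]
is a $\bG^2$-equivariant complex of $\mc O(\bG)$-modules. If $\mc K$ is central, there is a second such structure, and we obtain a quasi-coherent complex on $\bG\times\bG$. Let $\bM(\mc K)$ be its restriction to the locus where the second coordinate is $1$. By equivariance, this restriction is exact.

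Call a central kernel $\mc K$ \emph{admissible} if it is a filtered colimit of mixed complexes, and if the cohomology sheaves of all $\tr(T_W\mc K)$ are ind-lisse, with monodromy factoring through $\pi^I$. Admissibility is preserved by cones, filtered colimits, $T_{W,y}$ and $\Pi$. It holds for $\Delta$ by Theorem~\ref{known}.

For $y\in\Sigma$ one has $\bM(T_{W,y}\mc K)=W\otimes\bM(\mc K)$. If $\mc K$ is admissible, parallel transport along a path between two points of $\Sigma$ therefore acts on $W\otimes H^*\bM(\mc K)$. This action is $\mc O(\bG)$-linear and compatible with tensor products. So $H^*\bM(\mc K)$ is a module over $\mc O(\mc R)$, where $\mc R$ classifies pairs formed by a homomorphism from the fundamental groupoid of $(U,\Sigma)$ to $\hG$ and an element of $\bG$. The construction only uses additional legs. It thus applies to any exact functor of $\bM$ given by a perfect complex on $\bG$, and all the long exact sequences and spectral sequences below are $\mc O(\mc R)$-linear. The weight filtrations are $\mc O(\mc R)$-stable.

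The scheme $\mc R$ contains
\[
\mc R_\bs=\bG\times^S\Par_\bs,
\]
which is smooth of dimension $\dim\bG$. The map $\mc R_\bs\to\bG$ records Frobenius along $\Sigma$. For $\mc K=\Delta$ we recover the construction of Section~\ref{coh}, induced from $\hG$ to $\bG$.

Fix a $\bG$-stable prime $\mf q$ of $\mc O(\mc R_\bs)$. Let $d$ be its height and $\mf n=\mf q\cap\mc O(\bG)$.

\begin{lem}\label{minimal}
The prime $\mf q$ is minimal among the primes of $\mc O(\mc R_\bs)$ containing $\mf n$.
\end{lem}

\begin{proof}
At a point $\tau$, the map between the normal spaces to the $\bG$-orbits in $\mc R_\bs$ and in $\bG$ is $H^1(\mathbb Z,\mf s)\to H^1(|\Sigma|\mathbb Z,\hg)$. It is injective, because $\mf s=\hg^{\Gamma_0}$ is a direct summand of the $\Gamma$-module $\hg$. So each $\bG$-orbit meets each fibre of $\mc R_\bs\to\bG$ in an open set, and the same holds for $V(\mf q)$. Comparing the dimensions of general fibres, no larger irreducible set can map into $V(\mf n)$.
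\end{proof}

For admissible $\mc K$, put
\[
\bN(\mc K)=R\!\Hom_{\mc O(\bG)}\big(\mc O(\bG)/\mf n,\bM(\mc K)\big),\qquad
P^{(w)}(\mc K)=\bigoplus_j\big(\mathrm{gr}_{j+w}H^j\bN(\mc K)\big)_{\mf q},
\]
where $\mathrm{gr}$ refers to the weight filtration. We write $\bN(\mc K)\le w$ if $P^{(w')}(\mc K)=0$ for all $w'>w$. By \cite{De}, this holds when $\mc K$ has weights $\le w$. A triangle $\mc K_1\to\mc K_2\to\mc K_3$ gives a long exact sequence
\begin{equation}\label{les}
\cdots\to P^{(w)}(\mc K_1)\to P^{(w)}(\mc K_2)\to P^{(w)}(\mc K_3)\to P^{(w-1)}(\mc K_1)\to\cdots.
\end{equation}
By geometric semisimplicity and Lemma~\ref{orbits}, the modules $P^{(w)}(\mc K)$ lie over the reduced orbit of $\bs$.

\begin{prop}\label{depth}
Put $\Theta=(\Phi^L\Phi)^2$. Then $\bN(\Theta\Delta)\le-d$.
\end{prop}

\begin{proof}
We work with kernels on $\mc B'\times\mc B'$ which are Whittaker in both variables, and we replace $\tr(\mc K)$ by $\tr(\Phi^L\mc K\Phi)$. The assertion then concerns the admissible kernel $\mc K_0=\Phi\Phi^L$, which has weights $\le0$. The transpose of a Hecke functor is a Hecke functor, so the preceding sections apply in each variable. In particular both Hecke actions are $t$-exact by Lemma~\ref{exact}. So perverse truncations and weight filtrations preserve central structures, and also preserve the isomorphisms $T_W\mc K\simeq\mc KT_W$ over $U$ from which our central structures come.

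\emph{Step 1. Let $\mc K$ be perverse, pure, of type $\bs$, and central by such isomorphisms. Then $H^j\bM(\mc K)$ is a flat $\mc O(\mc R_\bs)$-module.}

Let $\mc C$ be the semisimple category of direct sums of simple kernels in $\mc A$ which have type $\bs$ on both sides. By the decomposition theorem $\Rep(S^2)$ acts on $\mc C$. The isomorphisms $T_W\mc K\simeq\mc KT_W$ commute with monodromy. So $\mc K$ lies in $\mc C$, and its central structure makes it a module over $\mc O(S)\in\Rep(S^2)$.

Let $K_1,K_2\in\mc C$ be simple. We claim that $\Hom(K_1,\rho\otimes K_2\otimes\rho')\ne0$ for only finitely many pairs of irreducible $\rho,\rho'$. For such a pair, $\rho\otimes K_2$ and $K_1\otimes\rho'^*$ have a common simple summand $K_3$. By adjunction, the supports of $K_3$ and $K_2$ have the same generic image in the second factor, and those of $K_3$ and $K_1$ have the same generic image in the first. So $K_3$ is non-zero on a quasi-compact open set which depends only on $K_1$ and $K_2$. The claim follows from Theorem~\ref{escape}.

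Thus, for $K\in\mc C$ of finite length, the free module $\mc O(S^2)\otimes K$ has a finite-dimensional endomorphism algebra. Its radical is nilpotent and stable under $S^2$. The image of the radical is then an equivariant submodule, hence of the form $\mc O(S^2)\otimes K'$, hence a direct summand. This forces the radical to vanish. So the category of $\mc O(S^2)$-modules in $\mc C$ is semisimple. The $\mc O(S)$-modules are its objects equivariant under the diagonal subgroup $S$, which is reductive, so they too form a semisimple category. Hence $\mc K$ is a direct summand of the free module $\mc O(S)\otimes\mc K$.

Forget the central structure of $\mc K$. Cyclicity commutes with monodromy. So $H^j\underline{\tr}(\mc K)$ is a $\bG^2$-equivariant quasi-coherent sheaf on the variety of triples $(\sigma_1,\sigma_2,\phi)$. Here $\sigma_1,\sigma_2$ are local systems isomorphic to $\bs$ and trivialized along $\Sigma$, and $\phi$ identifies one with the Frobenius pullback of the other. This variety is homogeneous, so the sheaf is flat. Passing to $\mc O(S)\otimes\mc K$ pulls it back to the variety where an isomorphism $\sigma_1\simeq\sigma_2$ is also given. The locus where this isomorphism is $1$ along $\Sigma$ is $\mc R_\bs$. This proves Step 1.

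\emph{Step 2. Let $\mc K_\infty=\varinjlim_m\Pi^m\mc K_0$, where $\Pi$ is attached to $\mf a_1$. Then $\bN(\mc K_\infty)\le-d$.}

By Lemma~\ref{minimal}, $\mf n$ contains a sequence of length $d$ which is regular on the local ring of $\mc R_\bs$ at $\mf q$. So $\Ext^i(\mc O(\bG)/\mf n,M)_{\mf q}=0$ for $i<d$ and every flat $\mc O(\mc R_\bs)$-module $M$. If $\mc K$ is as in Step 1, of weight $w$, we conclude that $\bN(\mc K)\le w-d$. The summands belonging to the other orbits of type $\mf a_1$ contribute nothing at $\mf q$.

By Lemma~\ref{proj}, $\pH^i(\mc K_\infty)$ is a filtered colimit of central perverse sheaves of type $\mf a_1$ and of weights $\le i$. These are admissible, being Hecke-lisse. Apply the preceding bound to their pure pieces of weight $>i-d$, and Deligne's bound to the rest. This gives $\bN(\pH^i(\mc K_\infty)[-i])\le-d$. By Lemma~\ref{bounds}(1), $\mc K_\infty$ is bounded above, and each $H^j\bN(\mc K_\infty)$ depends on finitely many of the $\pH^i$. Step 2 follows.

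\emph{Step 3. If $\bN(\mc K_0)\le w$, then $P^{(w)}(\mc K_0)\to P^{(w)}(\Pi^m\mc K_0)$ is injective.}

Put $n=rm$, and let $\mc H^j$ be the cohomology sheaves of $\bN(T_{V^{\boxtimes n}}\mc K_0)$. They are ind-lisse on $U^n$, with fibres $V^{\otimes n}\otimes H^j\bN(\mc K_0)$. There is a spectral sequence
\[
E_2^{b,j}=H_c^{2n+b}(U^n,\mc H^j\otimes\mc L^{\boxtimes n})(n)\ \Longrightarrow\ H^{b+j}\bN(\Pi^m\mc K_0),\qquad b\le0.
\]
At $\mf q$, the term $E_2^{b,j}$ has weights $\le b+j+w$. The differentials into $E^{0,j}$ come from total degree $j-1$, so they miss weight $j+w$. Hence the part of $E_2^{0,j}$ of that weight injects into the abutment. Since $P^{(w)}(\mc K_0)$ lies over the reduced orbit of $\bs$, the sum of these parts is $V^{\otimes n}\otimes P^{(w)}(\mc K_0)$. The map induced by $u^m$ is the injection given by $\det^{\otimes m}$.

By Steps 2 and 3, if $\bN(\mc K_0)\le w$ with $w>-d$, then $\bN(\mc K_0)\le w-1$. Starting from $w=0$ gives the proposition.
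\end{proof}

\section{Study of an arbitrary parameter}

\begin{proof}[Proof of Theorem~\ref{tf}]
Let $\mf p$ be an associated prime of the $\mc O(\mc R_\bs\times\hg)$-module $\Ind_S^{\bG}\mf P_\bs$. It is $\bG$-stable and homogeneous in $e$. Let $\mf q=\mf p\cap\mc O(\mc R_\bs)$, of height $d$. Over the residue field of $\mf q$, the prime $\mf p$ defines a cone in $\hg$, of dimension $a$ say. Then
\[
\dim V(\mf p)=\dim\bG-d+a .
\]
By Lemma~\ref{components}, $\bG\times^S\Art_\bs$ has pure dimension $\dim\bG$. So it suffices to prove $a\ge d$.

The map $c$, taken at any point outside $\Sigma$ and transported to $y_0$, makes the coordinates of $e$ act on all the modules $P^{(w)}(\mc K)$. We construct admissible kernels $\mc K_0=\Delta,\mc K_1,\dots$ such that
\begin{itemize}
\item[(i)] $\bN(\mc K_i)\le-i$;
\item[(ii)] $P_i=P^{(-i)}(\mc K_i)$ has a non-zero element killed by a homogeneous ideal $\mf p_i\supset\mf q$, whose cone has dimension $\le a-i$.
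\end{itemize}
For $i=0$ take $\mf p_0=\mf p$. Then (ii) holds because $P_0$ is the localization at $\mf q$ of the submodule of $\Ind_S^{\bG}\mf P_\bs$ killed by $\mf n$. Each $\mc K_i$ will be a finite extension of shifts and twists of direct sums of kernels $T_{W,y}\Delta$. So by Lemma~\ref{bounds}(2), the grading of $P_i$ is bounded below.

We stop if $P_i$ has a non-zero element killed by all coordinates of $e$. By (ii), this happens at the latest when $i=a$. Suppose that we have not stopped. Choose a new point $y\in U(k)\sm\Sigma$, and a linear form $\beta$ on $\hg$ whose conjugates span $\hg^*$. The form $\beta$ defines a map $\hg\to\Reg$. Composing it with $c_y$ and extending $\Reg$-linearly gives
\[
t:T_{\Reg,y}\mc K_i\to T_{\Reg,y}\mc K_i[2](1).
\]
Let $\mc K_{i+1}$ be the fibre of $t$. It is a module over $\Reg$ at $y$, so a path from $y_0$ to $y$ provides a new coordinate $g\in\hG$. We accordingly replace $\mc R$ by $\mc R\times\hG$ and $\mf q$ by its extension. This is a flat base change, and preserves all the bounds on $\bN$ obtained so far.

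The module $P'=P^{(-i)}(T_{\Reg,y}\mc K_i)$ is the localization of $P_i\otimes\mc O(\hG)$, and $t$ acts on it as the generic linear form $\beta(\on{Ad}(g)e)$. The associated primes of $P'$ are extended from those of $P_i$, and none of these contains all coordinates of $e$. So $t$ is injective on $P'$. By \eqref{les}, $\bN(\mc K_{i+1})\le-i-1$ and $P'/tP'\subset P_{i+1}$.

Let $M\subset P'$ be the submodule killed by $\mf p_i$. It is non-zero and its grading is bounded below, so $M/tM\ne0$. Since $t$ is injective on $P'$, the module $M/tM$ injects into $P'/tP'$. So (ii) holds with $\mf p_{i+1}=\mf p_i+(t)$, because a generic hyperplane lowers the dimension of a cone of positive dimension.

Let $i\le a$ be the index at which we stop. Suppose that $\mc K$ is built from the kernels $T_{W,y}\Delta$ and that $\bN(\mc K)\le w$. Convolution with a spherical complex of weights $\le b$ raises this bound by at most $b$. So Lemma~\ref{koszul} and \eqref{les} give
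\[
\bN(\Kos*\mc K)\le w,\qquad P^{(w)}(\Kos*\mc K)=\{x\in P^{(w)}(\mc K):\ ex=0\}.
\]
Applying this four times shows that $P^{(-i)}(\Theta\mc K_i)\ne0$. On the other hand, $\bN(\Theta\mc K_i)\le-d$, by Proposition~\ref{depth}, \eqref{les} and induction on $i$. Hence $d\le i\le a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\bs=\sigma|_{\Gamma_0}$. The functions of $\tau$ and of $e$ commute with the Hecke and excursion operators. So $(P^{\cusp}_{\{0\},\Reg})_\sigma$ is induced from an $S$-equivariant graded submodule $\mf Q\subset\mf P_\bs$, and
\[
(P^{\cusp}_{I,W})_\sigma=(\mf Q\otimes W)^S .
\]
Here $\Gamma^I$ acts through the universal parameter $\tau$. If $\mf Q=0$, take $\mf A_\sigma=0$.

Suppose $\mf Q\ne0$. Each element of $\mf Q$ is killed by a power of the ideal of excursion functions vanishing at $\sigma$. So $\tau$ has semisimplification $\sigma$ on the support of $\mf Q$. By Theorem~\ref{tf}, the associated primes of $\mf Q$ are generic points of components to which Lemma~\ref{components} applies. This proves (2). It also shows that $\mf Q$ injects into its restriction to the reduced open orbit $S/S_\psi$ of $(\sigma,e_\psi)$.

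In particular $\mf Q$ is killed by the ideal of the orbit $S/S_\sigma$ of $\sigma$ in $\Par_\bs$, which is closed because $\sigma$ is semisimple. Thus $\mf Q=\Ind_{S_\sigma}^S\mf A_\sigma$, where $\mf A_\sigma$ is the fibre of $\mf Q$ at $\sigma$. Frobenius reciprocity gives \eqref{formula}.

The fibre of $\Art_\bs$ over $\sigma$ is $\mf e_\sigma$. So $\mf A_\sigma$ is an $\mc O(\mf e_\sigma)$-module which injects into its restriction $\Ind_{S_\psi}^{S_\sigma}\mf A_\psi$ to the open orbit. This gives torsion-freeness and \eqref{arthur}. Classes of degree $j$ have Frobenius weight $j$, and Frobenius weights on $W_{\sigma_\psi^I}$ are the weights of the diagonal torus of $SL_2$. The assertion on Lefschetz operators follows from the normalization of $c$. All these constructions are made on $\mf Q$, independently of $I$ and $W$, which gives the stated compatibilities.
\end{proof}

\end{document}
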